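\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\AC{\mathcal{AC}}
\def\d{\partial}
\def\co{\colon}
\def\Wb{\overline{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Tors}{Tors}

\title{Alexander polynomials of rationally slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Alexander polynomials of the knots in $S^3$ that bound a disk in a rational homology ball. They are exactly the polynomials with $\Delta(1)=\pm1$ and $\Delta(t^2)\doteq f(t)f(t^{-1})$. We also show that such knots have algebraic order at most two. It was previously known that $\Delta(t^c)$ factors for some $c$ depending on the disk. Both results fail in higher dimensions.
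\end{abstract}

\maketitle

\section{Introduction}
Let $\cC$ be the \emph{knot concordance group}. Call a knot in $S^3$ \emph{rationally slice} when it is the boundary of an embedded disk in some rational homology $4$-ball. The classes of these knots make up the kernel of the projection
\[ \psi\co \cC\to\cC_\Q \]
to the \emph{rational concordance group}. Our results hold in both the smooth and the topological categories: the obstructions apply to locally flat disks, and the constructions are smooth.

We know many elements of $\ker\psi$. The first was the figure-eight knot, found by Cochran using \cite{FS84}, and Cha \cite{Cha07} produced a subgroup $(\Z/2\Z)^\infty$. Kawauchi \cite{Kaw09} proved that all strongly negative-amphichiral knots are rationally slice, and Di Prisa-Lee-\c{S}avk \cite{DLS25} removed the word ``strongly''. Hom-Kang-Park-Stoffregen \cite{HKPS22} found a subgroup $\Z^\infty$ in the smooth category, so amphichiral knots account for only a small part of the kernel.

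In this article, we bound $\ker\psi$ from above. The most basic property of slice knots is the Fox-Milnor condition $\Delta_K(t)\doteq f(t)f(t^{-1})$ \cite{FM66}. For a disk in a rational homology ball, the meridian is $c$ times a generator of the first homology of the exterior modulo torsion. The integer $c\geq1$ is called the \emph{complexity} of the disk, following Cochran-Orr \cite{CO93}. Duality then shows only that $\Delta_K(t^c)\doteq f(t)f(t^{-1})$ \cite{Cha07, CFHH13}, and there is no a priori bound on $c$. We show that the exponent two always works.

\begin{theorem}\label{thm:1}
A polynomial $\Delta\in\Z[t^{\pm1}]$ is the Alexander polynomial of a rationally slice knot if and only if $\Delta(1)=\pm1$ and
\[ \Delta(t^2)\doteq f(t)f(t^{-1}) \qquad\text{for some } f\in\Z[t^{\pm1}]. \]
In particular, the determinant of a rationally slice knot is a sum of two squares.
\end{theorem}

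Hartley-Kawauchi \cite{HK79} proved such a factorization for strongly negative-amphichiral knots by using the symmetry. As we will see, the polynomials in Theorem~\ref{thm:1} are exactly those of connected sums of slice knots and strongly negative-amphichiral knots. Thus the converse of Kawauchi's theorem, which fails up to concordance by \cite{HKPS22}, does hold for Alexander polynomials.

Next, let $\phi\co\cC\to\AC$ be Levine's homomorphism onto the \emph{algebraic concordance group}, whose elements have order $1$, $2$, $4$ or $\infty$ \cite{Lev69a, Lev69b}. A negative-amphichiral knot has order at most two. Also, the $(2,1)$-cable of a strongly negative-amphichiral knot is algebraically slice, since Kawauchi's disks have complexity two. These properties have analogues with no symmetry assumed.

\begin{theorem}\label{thm:alg}
If $K$ is rationally slice, then $\phi(K)$ has order at most two. If in addition $\Delta_K$ has no cyclotomic factor, then the $(2,1)$-cable of $K$ is algebraically slice.
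\end{theorem}

Cha \cite{Cha07} defined an \emph{algebraic rational concordance group} $\AC_\Q$ and a homomorphism $\AC\to\AC_\Q$ that vanishes on $\phi(\ker\psi)$. He proved that the corresponding obstruction is complete in higher odd dimensions. In particular, every Seifert matrix that dies in $\AC_\Q$ belongs to a rationally slice knotted $S^5$ in $S^7$. The classical dimension behaves differently.

\begin{corollary}\label{cor:index}
The subgroup $\phi(\ker\psi)$ has infinite index in the kernel of $\AC\to\AC_\Q$. For example, a knot with Conway polynomial
\[ 1-8z^2+16z^4+4z^6 \]
has order four in $\AC$ and is trivial in $\AC_\Q$, but it is not rationally slice.
\end{corollary}

We deduce these results from a statement about the disks themselves. If a disk has complexity $c$, then the infinite cyclic cover $X$ of its exterior has $c$ boundary components, and the image of $H^1(X;\Q)$ in $H^1(\d X;\Q)$ is a Lagrangian subspace invariant under the deck group. By its \emph{non-cyclotomic part}, we mean the largest invariant subspace on which a generator of the deck group has no root of unity as an eigenvalue. The next theorem says that the boundary components can only cancel in pairs.

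\begin{theorem}\label{thm:main}
Let $X$ be the infinite cyclic cover of the exterior of a slice disk in a rational homology ball. Then the non-cyclotomic part of the image of $H^1(X;\Q)\to H^1(\d X;\Q)$ is spanned by classes that are nonzero on at most two components of $\d X$.
\end{theorem}

The statement is suggested by Bonahon's work on automorphisms of surfaces that extend over a $3$-manifold \cite{Bon83}, where the $I$-bundles in the characteristic submanifold pair up pieces of the boundary. We have no such $3$-manifold, since we do not assume that anything is fibered. We use Casson-Gordon signatures \cite{CG78, CG86} instead, for characters of order $p^k$ with $p$ a large prime. The sum of these signatures over the $c$ boundary components is constant. Taking finite differences, as in the proof of the Darmois-Skitovich theorem in statistics \cite{KLR73}, we find that each summand is invariant under certain translations. On the other hand, modulo $\Z$ the signature is a nonsingular quadratic function of the character, which limits the possible translations. This use of the linking form goes back to Livingston-Naik \cite{LN99, LN01}. Letting $k$ tend to infinity gives Theorem~\ref{thm:main}.

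\begin{remark}
Roots of unity are excluded because we need the torsion in the homology of the finite cyclic covers to grow at the full rate. No hypothesis is needed in Theorem~\ref{thm:1}, or in the first half of Theorem~\ref{thm:alg}, since the cyclotomic factors can be treated there by classical arguments.
\end{remark}

It is asked in \cite{HKPS22} whether a non-slice knot can be slice in a $\Z/2\Z$-homology ball. We do not answer this question, but Theorem~\ref{thm:main} rules out one way of detecting an example. Cochran-Orr-Teichner \cite{COT03} associate a von Neumann $\rho$-invariant to each Lagrangian of the rational Alexander module of $K$, and show that one of these \emph{first-order signatures} vanishes if $K$ is slice (see also \cite{CHL10}). For rational sliceness, one has to consider instead all Lagrangians in the modules obtained by substituting $t^c$ for $t$. The applications in \cite{Kim22, Lee24, Lee25} rely on controlling these modules for every $c$, for instance through strong irreducibility of the Alexander polynomial \cite{BD12}. We show that the original obstruction applies in $\Z/2\Z$-homology balls.

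\begin{theorem}\label{thm:rho}
Suppose that $K$ is slice in a $\Z/2\Z$-homology ball and that $\Delta_K$ has no cyclotomic factor. Then the rational Alexander module of $K$ has a Lagrangian whose first-order signature is zero.
\end{theorem}

Kang-Park \cite{KP22} define the complexity of a rationally slice knot to be the least complexity of its disks. Our results point to the following question.

\begin{question}
Does every rationally slice knot have complexity at most two?
\end{question}

\section*{Organization}
Section~\ref{sec:background} fixes notation for infinite cyclic covers and collects the facts about Casson-Gordon signatures that we use. In Section~\ref{sec:signatures}, we derive an inequality of dimensions from these signatures, and in Section~\ref{sec:lagrangian}, we use it to prove Theorem~\ref{thm:main}. Section~\ref{sec:polynomials} contains the proofs of Theorems~\ref{thm:1} and~\ref{thm:alg} and of Corollary~\ref{cor:index}. We prove Theorem~\ref{thm:rho} in Section~\ref{sec:rho}.

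\section{Background}\label{sec:background}
All manifolds are oriented topological manifolds. The symbol $\doteq$ denotes equality up to a unit of the Laurent polynomial ring in question, and a polynomial $g$ is \emph{symmetric} if $g(t^{-1})\doteq g(t)$.

An \emph{isometric structure} is a finite-dimensional rational vector space with a nonsingular skew-symmetric form $\langle\,,\rangle$ and an isometry. It is \emph{metabolic} if it has an invariant Lagrangian subspace. If $P$ is an invariant isotropic subspace, then $P^\perp/P$ is an isometric structure in the same Witt class.

Let $K$ be a knot with Alexander polynomial $\Delta$. Let $M$ be the zero-surgery on $K$, with meridian $\mu$, and let $N$ be the infinite cyclic cover of $M$, with deck transformation $t$. The Alexander module
\[ H=H_1(N;\Z) \]
has a square presentation matrix over $\Z[t^{\pm1}]$ with determinant $\Delta$. By Milnor \cite{Mil68}, the cup product and $t$ make $H^1(N;\Q)$ into an isometric structure with characteristic polynomial $\Delta$, up to a unit. Taking its Witt class defines an injective homomorphism on $\AC$ \cite{Lev69b}.

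Write $\Delta=\Delta_0\Delta_1$, where $\Delta_0$ is the product of the cyclotomic factors of $\Delta$, with multiplicity. Both factors are symmetric, and $\Delta_1(1)=\pm1$. There is an orthogonal splitting
\[ H^1(N;\Q)=A_0\oplus A,\qquad A_0=\ker\Delta_0(t),\quad A=\ker\Delta_1(t). \]
We set $n=\dim A$.

Given $c\geq1$ and an isometric structure $E$ with isometry $t$, let $E^{[c]}$ be the space of sequences $(a_i)_{i\in\Z}$ in $E$ such that $a_{i+c}=ta_i$. This is an isometric structure with
\[ \langle a,b\rangle=\sum_{i=0}^{c-1}\langle a_i,b_i\rangle \qquad\text{and}\qquad (sa)_i=a_{i+1}. \]
The \emph{support} of a sequence is the set of residues $i$ modulo $c$ with $a_i\neq0$. The structure $H^1(N;\Q)^{[c]}$ has characteristic polynomial $\Delta(s^c)$, and it is the isometric structure of the $(c,1)$-cable of $K$ \cite{LM85}. The knot $K$ is trivial in $\AC_\Q$ exactly when this structure is metabolic for some $c$ \cite{Cha07}.

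Now suppose that $K$ bounds a locally flat disk in a rational homology ball, and let $V$ be the exterior of the disk. Then $\d V=M$, and the inclusion of $\mu$ in $V$ is an isomorphism on rational homology (see, e.g., \cite{CFHH13}). Fix the surjection $\pi_1(V)\to\Z$ that sends $\mu$ to the complexity $c$. Let $X$ be the associated infinite cyclic cover, with deck transformation $s$. We write $t=s^c$, so that
\[ \d X=N\sqcup sN\sqcup\dots\sqcup s^{c-1}N. \]
Since $V$ is compact, it is homotopy equivalent to a finite complex \cite{Wes77}.

Deck transformations act on cohomology by pullback. For $x\in H^1(X;\Q)$ and $i\in\Z$, put
\[ x_i=(s^ix)|_N\in H^1(N;\Q). \]
The same formula identifies $H^1(\d X;\Q)$ with $H^1(N;\Q)^{[c]}$. By \cite{Mil68}, the space $H_*(X;\Q)$ is finite-dimensional and the pair $(X,\d X)$ satisfies three-dimensional Poincar\'e duality over $\Q$. This gives the following standard fact; see also \cite[Theorem 4.4]{COT03} and \cite[Chapter 5]{Cha07}, where it is phrased in terms of the Blanchfield form.

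\begin{lemma}\label{lem:lagrangian}
The image of $H^1(X;\Q)$ in $H^1(N;\Q)^{[c]}$ is an $s$-invariant Lagrangian.\qed
\end{lemma}

Let $U\subset H^1(X;\Q)$ be the subspace of classes killed by a power of $\Delta_1(t)$, and let
\[ L=\{(x_i)_{i\in\Z}\mid x\in U\}\subset A^{[c]}. \]
Restriction commutes with $t$, so it respects primary decompositions. Hence $L$ is the non-cyclotomic part of the image, and it is an $s$-invariant Lagrangian in $A^{[c]}$.

We turn to Casson-Gordon signatures \cite{CG78}. A \emph{character} on a space is a homomorphism from its first homology to $\Q/\Z$, which we also view as a subgroup of $U(1)$. To a character $\chi$ on a closed $3$-manifold $Y$ is associated a number $\sigma(Y,\chi)\in\Q$, additive under disjoint union. If $Y$ bounds a compact $4$-manifold $W$ over which $\chi$ extends, then
\begin{equation}\label{eq:defect}
\sigma(Y,\chi)=\sign_\chi W-\sign W,
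\end{equation}
where $\sign_\chi W$ is the signature of the twisted intersection form on $H_2(W;\mathbb C_\chi)$. The manifold $W$ need not be smooth, since the reduced topological bordism groups of a finite cyclic group are torsion.

Suppose that $Y$ is surgery on a framed link with $r$ components and linking matrix $\Lambda$. A character on $Y$ is given by its values on the meridians, that is, by a vector $a\in\Q^r/\Z^r$ with $\Lambda a\in\Z^r$. Define
\[ \beta(a,a')=a^T\Lambda a'\in\Q/\Z. \]
This depends only on the restrictions of the two characters to $\Tors H_1(Y;\Z)$. Up to sign, it is the dual of the linking form. So it is a nonsingular symmetric pairing on $\Hom(\Tors H_1(Y;\Z),\Q/\Z)$, and it is invariant under orientation-preserving homeomorphisms of $Y$.

\begin{lemma}\label{lem:congruence}
For every character $\chi$ on $Y$, we have $\sigma(Y,\chi)\equiv-2\beta(\chi,\chi)\pmod\Z$.
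\end{lemma}

\begin{proof}
We may assume that $\chi$ has order $m>1$. Represent it by $a=v/m$ with $v\in\Z^r$. Gilmer's surgery formula \cite[Theorem 3.6]{Gil81}, which extends \cite[Lemma 3.1]{CG78}, states that
\[ \sigma(Y,\chi)=\sigma_{J}(e^{2\pi i/m})-\sign\Lambda+\frac{2(m-1)}{m^2}\,v^T\Lambda v, \]
where $\sigma_J$ is the Levine-Tristram signature of a cable $J$ of the surgery link. The first two terms are integers. The last term is $2v^T\Lambda a-2a^T\Lambda a$, and $v^T\Lambda a$ is an integer.
\end{proof}

\noindent The sign in Lemma~\ref{lem:congruence} depends on conventions and will play no role.

\section{Casson-Gordon signatures and rational slice disks}\label{sec:signatures}
We keep the notation of Section~\ref{sec:background}, and assume in this section that $c\geq2$. Define the following subspaces of $A$, where $1\leq j\leq c-1$:
\[ G=\{x_0\mid x\in L\},\qquad Z_j=\{x_0\mid x\in L,\ x_j=0\},\qquad Z=\bigcap_{j=1}^{c-1}Z_j. \]
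Our aim is to prove the following inequality.

\begin{proposition}\label{prop:dimension}
We have $\dim G+\dim Z\leq n$.
\end{proposition}

The proof has four steps:
\begin{enumerate}
\item Reduce classes in $U$ modulo $p^k$ to obtain characters on a finite cyclic cover of $V$.
\item Show that the sum of their signatures over the boundary is constant.
\item Take finite differences to show that the characters coming from $G$ and from $Z$ are orthogonal under $\beta$.
\item Count characters as $k\to\infty$.
\end{enumerate}

We begin by choosing the prime. The module $H_*(X;\Z)$ is finitely generated over $\Z[s^{\pm1}]$, and $H_*(X;\Q)$ is finite-dimensional. Hence $H_*(X;\Z)$ is annihilated by some $\delta\in\Z[s]$ with $\delta(0)\neq0$. Fix an odd prime $p$ that divides none of the following nonzero integers: the top and bottom coefficients of $\delta$, the top and bottom coefficients of $\Delta$, and the resultant of $\Delta_0$ and $\Delta_1$. Let $R=\Z_{(p)}$.

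By the choice of $p$, the module $H_*(X;\Z)\otimes R$ is finitely generated over $R$. In particular,
\begin{equation}\label{eq:finite}
H_*(X;\F_p)\text{ is finite.}
\end{equation}
Let $B=H_1(X;\Z)$. Then
\[ U_R=U\cap\Hom(B,R) \]
is an $s$-invariant finitely generated free $R$-module that spans $U$. A power of $\Delta_1(t)$ kills $U_R$ and $\Delta_1(1)=\pm1$, so $t-1$ is invertible on $U_R$.

Likewise, $H\otimes R$ is finitely generated over $R$. It is free, because $H\otimes\Q$ and $H\otimes\F_p$ both have dimension $\deg\Delta$. By the condition on the resultant,
\[ H\otimes R=H^{(0)}\oplus H^{(1)}, \]
where $H^{(i)}$ is the kernel of $\Delta_i(t)$. The module $H^{(1)}$ is free of rank $n$, and its dual is
\[ A_R=A\cap\Hom(H,R). \]
Note that $x_i\in A_R$ for all $x\in U_R$ and all $i$.

Choose $q_0\geq1$ such that $t^{q_0}$ is the identity modulo $p$ on both $U_R$ and $H^{(1)}$. For an integer $k\geq1$, we write $q=q_0p^{k-1}$.

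\begin{lemma}\label{lem:growth}
The endomorphism $t^q-1$ is divisible by $p^k$ on $U_R$ and on $H^{(1)}$. The group
\[ T=H^{(1)}/(t^q-1)H^{(1)} \]
has order $Cp^{n(k-1)}$, where $C$ is a positive integer independent of $k$.
\end{lemma}

\begin{proof}
Let $\tau=1+pe$, where $e$ is an endomorphism of a finitely generated free $R$-module. Since $p$ is odd,
\[ 1+\tau+\dots+\tau^{p-1}=\sum_{j=1}^{p}\binom pj(pe)^{j-1}\equiv p\pmod{p^2}. \]
So $\tau^p-1$ is $p(\tau-1)$ times an automorphism. By induction, $t^q-1$ is $p^{k-1}(t^{q_0}-1)$ times an automorphism on each of the two modules. Both statements follow, with $C$ the order of the cokernel of $t^{q_0}-1$ on $H^{(1)}$. This cokernel is finite because no root of $\Delta_1$ is a root of unity.
\end{proof}

Until the end of the proof of Lemma~\ref{lem:orthogonal}, we fix $k$. Consider the finite cyclic covers
\[ V_q=X/\langle t^q\rangle\qquad\text{and}\qquad M_q=N/\langle t^q\rangle. \]
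The map $s$ descends to an orientation-preserving homeomorphism of $V_q$, and
\[ \d V_q=M_q\sqcup sM_q\sqcup\dots\sqcup s^{c-1}M_q. \]
We have $\pi_1(V_q)=\pi_1(X)\rtimes\langle\mu^q\rangle$, and similarly for $M_q$. Thus
\[ H_1(V_q;\Z)=B/(t^q-1)B\oplus\Z[\mu^q],\qquad H_1(M_q;\Z)=H/(t^q-1)H\oplus\Z[\mu^q], \]
where $[\mu^q]$ denotes the homology class of $\mu^q$.

Identify $p^{-k}R/R$ with $p^{-k}\Z/\Z\subset\Q/\Z$. For $x\in U_R$, let $\chi_x$ be the character on $V_q$ that sends $b\in B$ to $x(b)/p^k$ and sends $[\mu^q]$ to zero. For $y\in A_R$, the same formulas define a character $\chi_y$ on $M_q$. These are well-defined by Lemma~\ref{lem:growth}, and they are additive in $x$ and $y$.

\begin{lemma}\label{lem:restriction}
For $x\in U_R$ and $i\geq0$, the restriction of $(s^i)^*\chi_x$ to $M_q$ is $\chi_{x_i}$.
\end{lemma}

\begin{proof}
The case $i=0$ is clear, so it suffices to show that $s^*\chi_x=\chi_{sx}$. The two characters agree on $B$. It remains to see that $\chi_x$ vanishes on $s_*[\mu^q]$.

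The map $s_*$ is induced by conjugation by an element of $\pi_1(V)$, which takes $\mu$ to $g\mu$ for some $g\in\pi_1(X)$. Hence
\[ s_*[\mu^q]=[(g\mu)^q]=(1+t+\dots+t^{q-1})[g]+[\mu^q]. \]
Since $t-1$ is invertible on $U_R$, we have
\[ (1+t+\dots+t^{q-1})x=(t^q-1)(t-1)^{-1}x\in p^kU_R. \]
Therefore $\chi_x(s_*[\mu^q])=0$.
\end{proof}

Given a root of unity $\omega$, let $\theta_\omega$ be the character on $V_q$ that vanishes on $B$ and sends $[\mu^q]$ to $\omega$. It is $s$-invariant. We use the same notation for its restriction to $M_q$.

\begin{lemma}\label{lem:constant}
There is a root of unity $\omega$ such that the function
\[ F\co A_R\to\Q,\qquad F(y)=\sigma(M_q,\theta_\omega+\chi_y), \]
satisfies
\begin{equation}\label{eq:constant}
\sum_{i=0}^{c-1}F(x_i)=-\sign V_q\qquad\text{for all }x\in U_R.
\end{equation}
\end{lemma}

\begin{proof}
We follow Casson-Gordon \cite{CG86}. Fix $x\in U_R$, let $\zeta=e^{2\pi i/p^k}$, and let $w$ be an indeterminate. Let $C_*$ be the chain complex of a finite complex homotopy equivalent to $V_q$, with coefficients in $\Z[\zeta][w^{\pm1}]$ twisted by
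\[ b+m[\mu^q]\mapsto\zeta^{x(b)}w^m. \]
Reducing modulo $1-\zeta$ gives a complex over $\F_p[w^{\pm1}]$ with homology $H_*(X;\F_p)$. By \eqref{eq:finite}, it becomes acyclic over the field $\F_p(w)$. A minor that is nonzero modulo $1-\zeta$ is nonzero, so the ranks of the differentials of $C_*$ over $\Q(\zeta)(w)$ are at least their ranks over $\F_p(w)$. Hence $C_*$ is acyclic over $\Q(\zeta)(w)$. It follows that substituting a nonzero complex number for $w$ gives an acyclic complex of complex vector spaces, with finitely many exceptions.

There are only finitely many characters $\chi_x$. So we may choose one root of unity $\omega$ such that the homology of $V_q$ twisted by $\theta_\omega+\chi_x$ vanishes for every $x\in U_R$. All of the twisted signatures are then zero, and \eqref{eq:constant} follows from \eqref{eq:defect} and Lemma~\ref{lem:restriction}.
\end{proof}

Consider the following submodules of $A_R$:
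\[ G_R=\{x_0\mid x\in U_R\},\qquad Z_R=\bigcap_{j=1}^{c-1}\{x_0\mid x\in U_R,\ x_j=0\}. \]
We have $Z_R\subset G_R$. By clearing denominators, we see that $G_R$ spans $G$ and $Z_R$ spans $Z$. Neither module depends on $k$.

\begin{lemma}\label{lem:orthogonal}
If $y\in G_R$ and $z\in Z_R$, then $\beta(\chi_y,\chi_z)=0$.
\end{lemma}

\begin{proof}
For $1\leq j\leq c-1$, choose $\ell^j\in U_R$ with $\ell^j_0=z$ and $\ell^j_j=0$. Let $D_j$ be the difference operator on functions $\Phi\co U_R\to\Q$ given by
\[ (D_j\Phi)(x)=\Phi(x+\ell^j)-\Phi(x). \]
These operators commute. Apply $D_1D_2\cdots D_{c-1}$ to \eqref{eq:constant}. The right hand side is killed, since $c\geq2$. For $j\geq1$, the term $F(x_j)$ is killed by $D_j$. So the remaining term $F(x_0)$ is killed as well.

This says that for each $y\in G_R$, the function $m\mapsto F(y+mz)$ on $\Z$ has vanishing $(c-1)$-st difference. It is therefore a polynomial in $m$. It is also periodic with period $p^k$, so it is constant. Applying this to both $y$ and $0$, and using Lemma~\ref{lem:congruence}, we obtain
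\[ 0=F(y+z)-F(y)-F(z)+F(0)\equiv-4\beta(\chi_y,\chi_z)\pmod\Z. \]
The element $\beta(\chi_y,\chi_z)$ is also killed by the odd number $p^k$, so it is zero.
\end{proof}

We can now prove the inequality.

\begin{proof}[Proof of Proposition~\ref{prop:dimension}]
The $p$-primary part of $\Tors H_1(M_q;\Z)$ is $T_0\oplus T$, where $T$ is as in Lemma~\ref{lem:growth} and $T_0$ is the torsion subgroup of $H^{(0)}/(t^q-1)H^{(0)}$. Write $\widehat T_0$ and $\widehat T$ for their groups of homomorphisms to $\Q/\Z$. The pairing $\beta$ is nonsingular on $\widehat T_0\oplus\widehat T$, and $t$ is an isometry of it. For $a\in\widehat T$ and $b\in\widehat T_0$, we have
\[ \beta(a,\Delta_1(t^{-1})b)=\beta(\Delta_1(t)a,b)=0. \]
Since $\Delta_1$ is symmetric and coprime to $\Delta_0$ modulo $p$, the map $\Delta_1(t^{-1})$ is invertible on $\widehat T_0$. So the two summands are orthogonal, and $\beta$ is nonsingular on $\widehat T$.

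For $y\in A_R$, the restriction of $\chi_y$ to $\Tors H_1(M_q;\Z)$ lies in $\widehat T$, and this defines an injection
\[ A_R/p^kA_R\hookrightarrow\widehat T. \]
A submodule of $A_R$ of rank $d$ has finite index in a direct summand of rank $d$. So its image in $A_R/p^kA_R$ has order at least $p^{kd}$ divided by this index. Apply this to $G_R$ and $Z_R$, and call the two indices $C_G$ and $C_Z$. By Lemma~\ref{lem:orthogonal}, their images in $\widehat T$ are orthogonal, so the product of their orders is at most the order of $\widehat T$. Thus
\[ p^{k(\dim G+\dim Z)}\leq C_GC_Z\cdot Cp^{n(k-1)}. \]
This holds for every $k$, with constants independent of $k$. Hence $\dim G+\dim Z\leq n$.
\end{proof}

\section{The Lagrangian of a rational slice disk}\label{sec:lagrangian}
In this section, we prove Theorem~\ref{thm:main} and use it to find a square root of $t$. Given Proposition~\ref{prop:dimension}, both arguments are linear algebra.

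For $0\leq j\leq c-1$, let $L_j\subset L$ be the subspace of sequences with support contained in $\{0,j\}$, and let
\[ W_j=\{x_0\mid x\in L_j\}. \]
These subspaces are $t$-invariant, and $W_0\subset W_j\subset G$. For $j\geq1$, the shift $s^j$ takes $L_j$ isomorphically to $L_{c-j}$, so
\begin{equation}\label{eq:otherend}
\{x_j\mid x\in L_j\}=W_{c-j}.
\end{equation}

\begin{lemma}\label{lem:perp}
We have $G^\perp=W_0$, and $Z_j^\perp=W_j$ for $1\leq j\leq c-1$.
\end{lemma}

\begin{proof}
For $a\in A$, let $\hat a\in A^{[c]}$ be the sequence with support in $\{0\}$ and $\hat a_0=a$. Then $a\in G^\perp$ if and only if $\hat a\in L^\perp=L$, which means that $a\in W_0$.

Let $S_j\subset A^{[c]}$ be the space of sequences with support in $\{j\}$. The elements of $L$ with $x_j=0$ form the subspace $L\cap S_j^\perp$, whose orthogonal complement is $L+S_j$. So $a\in Z_j^\perp$ if and only if $\hat a\in L+S_j$, which means that $a\in W_j$.
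\end{proof}

In particular, $W_0$ is isotropic, and $G/W_0=W_0^\perp/W_0$ is an isometric structure. Write $\Wb_j=W_j/W_0$.

\begin{proposition}\label{prop:splitting}
There is an orthogonal direct sum decomposition
\[ G/W_0=\Wb_1\oplus\dots\oplus\Wb_{c-1}. \]
\end{proposition}

\begin{proof}
If $c=1$, then $G=W_0$ and there is nothing to prove. Let $c\geq2$. By Lemma~\ref{lem:perp}, we have $W_1+\dots+W_{c-1}=Z^\perp$. By Proposition~\ref{prop:dimension}, this subspace of $G$ has dimension $n-\dim Z\geq\dim G$. So it equals $G$.

If $x\in L_i$ and $x'\in L_j$ with $i\neq j$, then their supports can only meet at $0$. Since $L$ is isotropic,
\[ \langle x_0,x'_0\rangle=\langle x,x'\rangle=0. \]
Thus the $\Wb_j$ are pairwise orthogonal subspaces that span a space with a nonsingular form. It follows that the form is nonsingular on each of them and that their sum is direct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
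We show that every $x\in L$ is a sum of elements of $L$ whose supports have size at most two, by induction on the size of the support $S$ of $x$. We may assume that $|S|\geq3$ and, after applying a power of $s$, that $0\in S$.

If $j\notin S$, then the support of an element of $L_j$ can only meet $S$ at $0$, so $x_0$ is orthogonal to $W_j$. By Proposition~\ref{prop:splitting}, it follows that
\[ x_0\in\sum_{j\in S}W_j. \]
So by subtracting elements of the $L_j$ with $j\in S$ from $x$, we obtain an element of $L$ with support in $S\setminus\{0\}$. This completes the induction.
\end{proof}

We now use the cyclic symmetry. It matches $\Wb_j$ with $\Wb_{c-j}$, so that only the middle summand can survive in the Witt group. Define
\begin{equation}\label{eq:P}
P=W_0+\sum_{1\leq j<c/2}\{x_0+x_j\mid x\in L_j\}\subset A.
\end{equation}

\begin{proposition}\label{prop:root}
The subspace $P$ is $t$-invariant and isotropic. If $c$ is odd, then $P$ is a Lagrangian. For any $c$, there is an automorphism $u$ of $P^\perp/P$ such that
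\[ u^2=t\qquad\text{and}\qquad\langle ua,ub\rangle=-\langle a,b\rangle. \]
\end{proposition}

\begin{proof}
Let $1\leq j\leq c-1$. We define a linear map
\[ u_j\co\Wb_j\to\Wb_{c-j},\qquad u_j[x_0]=[x_j]\quad\text{for }x\in L_j. \]
The target is correct by \eqref{eq:otherend}. To see that $u_j$ is well-defined, suppose that $x_0\in W_0$. After subtracting an element of $L_0$, we may assume that $x$ has support in $\{j\}$. Then $s^jx\in L_0$, so $x_j\in W_0$.

The map $u_j$ commutes with $t$. Since $L$ is isotropic, for $x,x'\in L_j$ we have
\[ \langle x_0,x_0'\rangle+\langle x_j,x_j'\rangle=0, \]
so $u_j$ reverses the sign of the form. Finally, $s^jx\in L_{c-j}$ has entries $x_j$ and $x_c=tx_0$ in positions $0$ and $c-j$. Hence
\[ u_{c-j}u_j=t, \]
and each $u_j$ is an isomorphism.

The subspace $P/W_0$ is the sum of the graphs of the $u_j$ with $j<c/2$. Each graph is a $t$-invariant Lagrangian in $\Wb_j\oplus\Wb_{c-j}$. By Proposition~\ref{prop:splitting}, we conclude that $P$ is invariant and isotropic, that $P^\perp/P=0$ if $c$ is odd, and that $P^\perp/P\cong\Wb_{c/2}$ if $c$ is even. In the even case, take $u=u_{c/2}$.
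\end{proof}

\section{Alexander polynomials and algebraic concordance}\label{sec:polynomials}
We now deduce Theorems~\ref{thm:1} and~\ref{thm:alg} from Proposition~\ref{prop:root}, and then give the examples for Corollary~\ref{cor:index}.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Suppose first that $K$ is rationally slice. We work in $\Q[t^{\pm1}]$.

By Lemma~\ref{lem:lagrangian}, we have $\Delta(s^c)\doteq e(s)e(s^{-1})$, where $e$ is the characteristic polynomial of $s$ on the Lagrangian. Since $e$ has real coefficients, every root of $\Delta$ on the unit circle has even multiplicity. So $\Delta_0=d^2$ for some symmetric polynomial $d$.

Let $P$ and $u$ be as in Proposition~\ref{prop:root}. Let $g$ be the characteristic polynomial of $t$ on $P$, let $\lambda$ be that of $t$ on $P^\perp/P$, and let $h$ be that of $u$. Since $A/P^\perp$ is dual to $P$,
\[ \Delta_1(t)\doteq g(t)g(t^{-1})\lambda(t). \]
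The equation $u^2=t$ gives $\lambda(t^2)\doteq h(t)h(-t)$. The adjoint of $u$ is $-u^{-1}$, which gives $h(-t)\doteq h(t^{-1})$. Therefore
\[ \Delta(t^2)\doteq f(t)f(t^{-1}),\qquad\text{where } f(t)=d(t^2)g(t^2)h(t). \]
Rescale $f$ to be a primitive integral polynomial. Since $\Delta$ is primitive, the equation then holds up to a unit of $\Z[t^{\pm1}]$ by Gauss's lemma. Setting $t=i$, we get $|\Delta(-1)|=|f(i)|^2$, which is a sum of two squares.

For the converse, we use two realization theorems. Terasaka \cite{Ter59} showed that if $g\in\Z[t]$ and $g(1)=\pm1$, then $g(t)g(t^{-1})$ is the Alexander polynomial of a ribbon knot. Boyle-Chen \cite{BC24} showed that if $Q\in\Z[z]$ and $Q(0)=1$, then $Q(z)Q(-z)$ is the Conway polynomial of a strongly negative-amphichiral knot. Such a knot is rationally slice by \cite{Kaw09}.

Suppose that $\Delta(1)=\pm1$ and $\Delta(t^2)\doteq f(t)f(t^{-1})$. Then $\Delta$ is symmetric, so
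\[ \Delta(t)\doteq g(t)g(t^{-1})\lambda_1(t)\cdots\lambda_m(t), \]
where the $\lambda_i$ are the symmetric irreducible factors of odd multiplicity. By taking connected sums, it is enough to realize each $\lambda=\lambda_i$.

Every irreducible factor of $\lambda(t^2)$ has odd multiplicity in $\Delta(t^2)$, so it cannot be symmetric. In particular, $\lambda(t^2)$ is reducible. Squaring maps the roots of any irreducible factor onto the roots of $\lambda$, so there are exactly two factors, and $\lambda(t^2)\doteq h(t)h(-t)$ with $h$ irreducible. Since $h(t^{-1})$ also divides $\lambda(t^2)$ and $h$ is not symmetric, we have $h(t^{-1})\doteq h(-t)$.

So the involution $\alpha\mapsto-\alpha^{-1}$ permutes the roots of $h$. It fixes none of them, because $\lambda(-1)$ is odd. Hence $h(t)\doteq Q(t-t^{-1})$ for some $Q\in\Z[z]$. As $h(1)=\pm1$, we may take $Q(0)=1$. A knot with Conway polynomial $Q(z)Q(-z)$ has Alexander polynomial $\lambda$, as required.
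\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $E=P^\perp/P$, which has the same Witt class as $A$. The graph of $u$ is an invariant Lagrangian in $E\oplus E$. So this class has order at most two.

We next consider $A_0$. It is Witt equivalent to a sum of structures, each of which is annihilated by a cyclotomic polynomial and hence comes from a hermitian form over a cyclotomic field. The signatures of these forms are proportional to the jumps of the Levine-Tristram signature function of $K$, which vanish by Cha-Ko \cite{CK02}. A hermitian form over a cyclotomic field is determined by its rank, its determinant modulo norms, and its signatures \cite[Chapter 10]{Sch85}. A form with vanishing signatures has even rank, so it has the same invariants as its negative. Hence the class of $A_0$ also has order at most two, and so does $\phi(K)$.

If $\Delta$ has no cyclotomic factor, then the isometric structure of the $(2,1)$-cable is $A^{[2]}$, which is Witt equivalent to $E^{[2]}$. Since $u^2=t$, the sequences $(u^ia)_{i\in\Z}$ with $a\in E$ belong to $E^{[2]}$. They form an $s$-invariant Lagrangian.
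\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
For $m\geq1$, let $K_m$ be any knot with Conway polynomial
\[ \nabla_m(z)=1-8m^2z^2+16m^4z^4+4m^4z^6. \]
We first show that $K_m$ is trivial in $\AC_\Q$. We have $\Delta_{K_m}(s^4)\doteq\nabla_m(z)$ for $z=s^2-s^{-2}$. Put $v=s-s^{-1}$, so that
\[ z^2=v^2(v^2+4)\qquad\text{and}\qquad z^2+4=(v^2+2)^2, \]
and define
\[ f(s)=1+2m^2z^2(v^2+2)+2mv(v^2+4). \]
Replacing $s$ by $s^{-1}$ changes the sign of the last term only. Thus
\begin{align*}
f(s)f(s^{-1})&=1+4m^2z^2(v^2+2)+4m^4z^4(z^2+4)-4m^2z^2(v^2+4)\\
&=\nabla_m(z).
\end{align*}
At a common root of $f(s)$ and $f(s^{-1})$ we would have $v(v^2+4)=0$, and then $f(s)=1$. So the two factors are coprime. It follows that the kernel of $f(s)$ is an invariant Lagrangian in $H^1(N;\Q)^{[4]}$, and $K_m$ is trivial in $\AC_\Q$.

Setting $z^2=-4$, we find that $K_m$ has determinant $32m^2+1$. Consider the homomorphism
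\[ \nu\co\AC\to\bigoplus_{\ell\equiv3\ (\mathrm{mod}\ 4)}\Z/2\Z \]
that records the parity of the exponent of each such prime $\ell$ in the determinant. By Theorem~\ref{thm:1}, it vanishes on $\phi(\ker\psi)$. If $\ell\equiv3\pmod8$, then $-2$ is a square modulo $\ell$, so $\ell$ divides $32m^2+1$ for some $m$. Replacing $m$ by $m+\ell$ if necessary, we may assume that $\ell^2$ does not. There are infinitely many such primes, so the classes $\nu(K_m)$ generate an infinite group. This proves the first statement.

The knot $K_1$ has determinant $33$, so it is not rationally slice. It has finite order in $\AC$, since it is trivial in $\AC_\Q$ and so has vanishing signatures. The $3$-primary part of the linking form of its double branched cover generates the Witt group $W(\F_3)\cong\Z/4\Z$. Hence its order is four; compare \cite{LN01}.
\end{proof}

\section{First-order signatures and $\Z/2\Z$-homology balls}\label{sec:rho}
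In this last section, we prove Theorem~\ref{thm:rho}. We assume that $\Delta$ has no cyclotomic factor, so that $A=H^1(N;\Q)$.

Let $S\subset A$ be a $t$-invariant subspace. Evaluating classes in $S$ on loops gives a homomorphism
\[ \phi_S\co\pi_1(M)=\pi_1(N)\rtimes\langle\mu\rangle\to S^*\rtimes\Z. \]
Let $\rho(S)$ be the von Neumann $\rho$-invariant of $(M,\phi_S)$. Taking annihilators identifies the invariant Lagrangians $S$ of $A$ with the Lagrangians of the Blanchfield form on $H_1(N;\Q)$, and $\rho(S)$ is then the corresponding first-order signature \cite{CHL10}.

We need two facts from \cite[Sections 2 and 5]{COT03}:
\begin{enumerate}
\item\label{it:kernel} The $\rho$-invariant of a closed $3$-manifold and a homomorphism depends only on the kernel of the homomorphism.
\item\label{it:defect} Let $\Gamma$ be a poly-(torsion-free abelian) group, so that $\Q\Gamma$ is an Ore domain with a skew field of fractions $\mathcal K$. If $W$ is a compact $4$-manifold with a homomorphism $\pi_1(W)\to\Gamma$ and $H_2(W;\mathcal K)=0$, then the $\rho$-invariants of the components of $\d W$ add up to $-\sign W$.
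\end{enumerate}
Applying these to $V$ with $\Gamma=\Z$, we see that $\rho(0)=0$.

\begin{lemma}\label{lem:rho}
Let $E\subset L$ be a $t$-invariant subspace, and let $E_i=\{x_i\mid x\in E\}$. Then
\[ \sum_{i=0}^{c-1}\rho(E_i)=0. \]
\end{lemma}

\begin{proof}
Let $\widetilde E\subset U$ be the preimage of $E$, and let $\Gamma=\widetilde E^*\rtimes\Z$. Consider $V_1=X/\langle t\rangle$ with the homomorphism
\[ \pi_1(V_1)=\pi_1(X)\rtimes\langle\mu\rangle\to\Gamma \]
given by evaluation. The boundary of $V_1$ consists of the $c$ copies $s^iM$ of $M$. On $s^iM$, this homomorphism has the same kernel as $\phi_{E_i}$.

We claim that $H_*(V_1;\mathcal K)=0$. By Strebel \cite{Str74}, a map of free modules over the rational group ring of a torsion-free abelian group is injective if the induced map on coinvariants is injective. Apply this to the subgroup $\widetilde E^*$ of $\Gamma$. It shows that a square matrix over $\Q\Gamma$ is injective, and hence invertible over $\mathcal K$, whenever its image over $\Q[t^{\pm1}]$ has nonzero determinant. So the ranks of the differentials in the chain complex of $V_1$ over $\mathcal K$ are at least their ranks over $\Q(t)$. This complex is acyclic over $\Q(t)$ because $H_*(X;\Q)$ is finite-dimensional, and the claim follows.

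By \eqref{it:kernel} and \eqref{it:defect}, the sum in the lemma equals $-\sign V_1$. In particular, it does not depend on $E$. For $E=0$, it is $c\rho(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
For a disk in a $\Z/2\Z$-homology ball, the meridian generates $H_1(V;\Z/2\Z)$. Hence $c$ is odd, and the subspace $P$ in \eqref{eq:P} is an invariant Lagrangian by Proposition~\ref{prop:root}. We will show that $\rho(P)=0$. If $c=1$, this is Lemma~\ref{lem:rho} with $E=L$, so assume that $c\geq3$.

Applying Lemma~\ref{lem:rho} to $E=L_j$, and using \eqref{eq:otherend}, we get
\begin{equation}\label{eq:pairs}
\rho(W_j)+\rho(W_{c-j})=0\qquad\text{for }1\leq j\leq c-1.
\end{equation}
Now let
\[ E=\sum_{1\leq j<c/2}\{x+x'\mid x\in L_j,\ x'\in L_{c-j},\ x'_0=x_j\}. \]
This subspace is $t$-invariant. By \eqref{eq:otherend}, every $x\in L_j$ occurs in some pair $(x,x')$ as above, and so does every $x'\in L_{c-j}$. It follows that $E_0=P$, and that $E_i=W_{c-i}$ for $1\leq i\leq c-1$. So Lemma~\ref{lem:rho} gives
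\[ \rho(P)+\sum_{1\leq j<c/2}\big(\rho(W_j)+\rho(W_{c-j})\big)=0. \]
Together with \eqref{eq:pairs}, this shows that $\rho(P)=0$.
\end{proof}

\end{document}
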